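\documentclass{amsart}
\usepackage{amssymb}

\def\PP{{\mathbb P}}
\def\FF{{\mathbb F}}
\def\ol#1{\overline{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}
\title{Wild tails and the number of tame covers in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime, and consider the generic curve of genus $g$ with $r$
marked points in characteristic $p$, where $\chi=2g-2+r\geq 2$. We prove that
it has $(d!)^{\chi-o(1)}$ connected tame covers of degree $d$. Thus its tame
fundamental group has the same exponent of subgroup growth as the fundamental
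group of a Riemann surface of the same type. For $r=0$, the usual degeneration
method gives half of this exponent. The covers we construct have alternating or
symmetric monodromy. They are obtained in equal characteristic by patching
rational functions that have inseparable reduction and a wildly ramified tail.
\end{abstract}

\maketitle

\section{Introduction}\label{Sintro}
This paper asks how much of Riemann's existence theorem survives in
characteristic $p$. We answer the question on a logarithmic scale, for generic
curves and covers of large degree.

Let $X$ be a smooth projective curve of genus $g$ with $r$ marked points over an
algebraically closed field, and assume that $\chi=2g-2+r$ is positive. In
characteristic zero, the fundamental group of the punctured curve has
asymptotically $d\,(d!)^\chi$ open subgroups of index $d$ if $r>0$ (\cite{Hall}),
and twice as many if $r=0$ (\cite{MP}). In characteristic $p$, the tame
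fundamental group $\pi_1^t$ is a quotient of this group (\cite{SGA1}). Its open
subgroups correspond to those covers of a lift of $X$ that have good reduction.

Deciding which covers have good reduction is an old problem, and the general
answers depend on a $p$-Sylow subgroup $P$ of the Galois group. If $P$ is
trivial, all covers do. For three-point covers, Raynaud (\cite{Ra:sp}) and Wewers
(\cite{We}) treated the case $|P|=p$, and Obus (\cite{Ob:vc}, \cite{Ob:gr})
treated cyclic $P$. Their method is to analyze the stable reduction of a cover
with bad reduction. The original component is then inseparable, and a
\emph{vanishing cycles formula} limits the ramification of the tails attached to
it. However, almost every cover of degree $d$ has monodromy group $A_d$ or $S_d$,
and for fixed $p$ and large $d$ none of these results applies to it.

We use inseparable reduction in the opposite way, as a source of tame covers.
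Our main result is the following.

\begin{theorem}\label{Tmain}
Let $p$ be odd, and suppose $\chi=2g-2+r\geq2$. There is a constant
$C=C(p,g,r)$ such that, for all large $d$, the geometric generic curve of type
$(g,r)$ in characteristic $p$ has at least
$$(d!)^{\chi}\exp\bigl(-Cd\sqrt{\log d}\,\bigr)$$
pairwise non-isomorphic connected covers of degree $d$ that are tame, are
\'etale away from the marked points, and have monodromy group $A_d$ or $S_d$. In
particular, if $a_d$ is the number of open subgroups of index $d$ in $\pi_1^t$,
then
$$\lim_{d\to\infty}\frac{\log a_d}{\log d!}=2g-2+r.$$
\end{theorem}

\begin{remark}\label{Rmain}
\begin{enumerate}
\item[(i)] The theorem includes \'etale covers of the generic projective curve
of every genus $g\geq2$. The best earlier lower bound known to us in this case
is $(d!)^{g-1}$. It follows from work of Sa\"idi (\cite{Sa}) and Stevenson
(\cite{St}), who show that $\pi_1$ has a free profinite quotient of rank $g$.
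\item[(ii)] No free quotient can improve on the exponent $g-1$. An \'etale cover
of degree $m$ has $p$-rank at most $m(g-1)+1$, and this bounds the rank of any
free profinite quotient of its fundamental group.
\item[(iii)] For $g=0$ the proof applies to the line marked at
$0,\infty,1,\lambda,\ldots,\lambda^{r-3}$, with $\lambda$ transcendental over
$\FF_p$. So the theorem holds for every four-pointed line that is not defined
over $\ol{\FF}_p$.
\item[(iv)] The construction uses a transcendental modulus and simple
ramification points. We prove nothing for $p=2$, for the types $(0,3)$ and
$(1,1)$, or for curves over $\ol{\FF}_p$.
\end{enumerate}
\end{remark}

It is not hard to make many tame covers if extra branch points are allowed. Over
a valued field, if these points lie on distinct circles, each extra ramification
point of index $t$ multiplies the number of covers by roughly $d^t$. The first
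difficulty is to remove such a point while adding little to the degree. We do
this by patching in a small perturbation of the Frobenius map $y\mapsto y^q$,
with $q$ slightly larger than $t$. We call it an \emph{absorber}. It has one new
\'etale tail, which takes up nearly all of the room left by the vanishing cycles
formula (Remark \ref{Rvancycles}). This is what gives the exponent $\chi$.

The second difficulty is that each absorber has two unwanted simple branch points
of its own. They must be removed by covers branched only at the marked points,
which we call \emph{plugs}. Tame covers are rigid, so a plug cannot be moved to
where it is needed. We need plugs on $d^{1-o(1)}$ different circles, each of
degree $d^{o(1)}$. Proposition \ref{Pcontract} supplies them. It divides the
valuation of the position of a plug by a multiple of a given integer $M$, and the
part of the cost that depends on $M$ is additive.

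Several ingredients have precedents. Patching goes back to Harbater and Raynaud
(\cite{Ha}, \cite{Ra:ab}), and exchanging a wild tail for a tame branch point is
the idea behind the auxiliary cover of \cite{Ra:sp}. The tail
$y\mapsto y^q+y^{-t}$ is one of Abhyankar's covers (\cite{Ab}). Inseparable
limits of tame rational functions were studied by Osserman (\cite{Os}). The count
in \S\ref{Score} is of cut-and-join type (\cite{GJ}). Covers with a prescribed
component over the exterior of small discs appear, in mixed characteristic, in
\cite{OAI}.

\subsection{Section-by-section summary}
In \S\ref{Sbackground} we recall specialization and set up the patching
operation used throughout. Absorbers are constructed in \S\ref{Sfrob}, and plugs
in \S\ref{Splugs}. In \S\ref{Score} we count covers with extra branch points. The
pieces are assembled in \S\ref{Sproof}, which ends with consequences for good
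reduction and for Galois groups.

\subsection{Notation and conventions}
The prime $p$ is odd and $k=\ol{\FF}_p$. Let $K$ be the completed algebraic
closure of $k((\lambda))$, with valuation $v$ such that $v(\lambda)=1$, and put
$|\cdot|=e^{-v(\cdot)}$. From now on $X=\PP^1_K$, with coordinate $x$, and
$$S=\{0,\infty,1,\lambda,\ldots,\lambda^{\chi-1}\}.$$
Thus $S$ has $2g+r$ elements. Implied constants depend only on $p$, $g$ and $r$.

A \emph{cover} is a finite separable morphism of smooth projective curves all of
whose ramification indices are prime to $p$. Its source may be disconnected. We
identify curves over $K$ with their Berkovich analytifications. An \emph{open}
(resp.\ \emph{closed}) \emph{disc} in $\PP^1_K$ is the image of the open (resp.\
closed) unit disc under a M\"obius transformation.

\section{Background material}\label{Sbackground}

\subsection{Specialization and algebraization}\label{Sspec}
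For a family of smooth pointed curves, the specialization map of tame
fundamental groups is surjective, and these groups do not change under extension
of the algebraically closed base field (\cite[XIII]{SGA1}). Together with the
counts in characteristic zero recalled above, this gives $a_d=O(d\,(d!)^\chi)$.
The moduli stack of curves of type $(g,r)$ over $k$ is irreducible (\cite{DM}).
So it suffices, for each large $d$, to find \emph{one} smooth curve of type
$(g,r)$ over $K$ with as many covers as Theorem \ref{Tmain} asserts.

By rigid GAGA, a finite analytic cover of a projective curve is algebraic (see
\cite[Chapter 4]{FvdP}). We may therefore construct covers by gluing finite
covers of open sets.

\subsection{Kummer discs}
\begin{definition}
Let $h:Y\to\PP^1_K$ be a cover and $D$ an open disc. An open subset
$\Delta\subset Y$ is a \emph{Kummer disc of degree $e$ over $D$} if $p\nmid e$
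and $h$ maps $\Delta$ to $D$ by $\theta\mapsto\theta^e$, for suitable
identifications of $\Delta$ and $D$ with the open unit disc. The point
$\theta=0$ is its \emph{center}.
\end{definition}

Such a $\Delta$ is a connected component of $h^{-1}(D)$. It can be
\emph{shrunk} to a Kummer disc over any smaller open disc containing the image
of the center.

\begin{lemma}\label{Lkummer}
Suppose that $h-z_0=\theta^eU(\theta)$ on the disc $|\theta|<\rho$, where
$p\nmid e$ and $U$ is analytic without zeros. Then this disc is a Kummer disc
over $\{|z-z_0|<|U(0)|\rho^e\}$.
\end{lemma}

\begin{proof}
We have $U=U(0)(1+\epsilon)$ with $|\epsilon|<1$ everywhere, and
$\theta(1+\epsilon)^{1/e}$ is a coordinate on the disc.
\end{proof}

We will also apply this lemma after inverting either coordinate.

\subsection{Splicing}
\begin{lemma}\label{Lsplice}
Let $h:Y\to X$ be a cover with disjoint Kummer discs $\Delta_1$, $\Delta_2$ of
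the same degree $e$ over $D_1$, $D_2$. Suppose that $D_1\cup D_2=X$, and that
$A=D_1\cap D_2$ is an open annulus containing the image of neither center. Then
there are exactly $e$ isomorphisms $\Delta_1|_A\cong\Delta_2|_A$ over $A$.
Deleting the parts of $\Delta_1$ and $\Delta_2$ that do not lie over $A$, and
identifying the remaining parts by one of these isomorphisms, gives a cover of
$X$ of degree $\deg h-e$.
\end{lemma}

\begin{proof}
Each $\Delta_i|_A$ is obtained by extracting an $e$th root of a coordinate on
$A$. Two coordinates $z$, $z'$ on $A$ satisfy $z'=cz^{\pm1}(1+\epsilon)$ with
$|\epsilon|<1$, which proves the first statement. The space
$h^{-1}(D_i)\setminus\Delta_i$ is finite over $D_i$. For $i=1,2$, its
restrictions to $A$ differ only in that the first contains $\Delta_2|_A$ and the
second contains $\Delta_1|_A$. Glue them and apply GAGA.
\end{proof}

We call this operation \emph{splicing} $\Delta_1$ to $\Delta_2$. It removes the
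two centers and changes nothing outside $\Delta_1\cup\Delta_2$, so it can be
repeated on other, disjoint, Kummer discs. A connected curve stays connected when
finitely many disjoint closed discs are deleted. Hence splicing joins the
components containing $\Delta_1$ and $\Delta_2$ and disconnects nothing.

\begin{lemma}\label{Lpush}
Let $Z=\PP^1_K$, and let $B_Z\subset D_Z$ be a closed and an open disc in $Z$.
Let $h:Y\to Z$ be a connected cover with a Kummer disc $\Delta$ of degree $e$
over $Z\setminus B_Z$, whose center does not lie over $D_Z$. Let
$\beta:Z\to X$ be a cover mapping $D_Z$ isomorphically onto an open disc $D$.
Put $B=\beta(B_Z)$, and choose a $K$-point $c\notin D$. Then $\Delta$ can be
replaced by a Kummer disc of degree $e$ over $X\setminus B$, with center over
$c$, so as to give a connected cover of $X$ that equals $\beta\circ h$ on
$Y\setminus\Delta$. Its degree is $(\deg h-e)\deg\beta+e$.
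\end{lemma}

\begin{proof}
Over $X\setminus B$, take the disjoint union of
$(\beta h)^{-1}(X\setminus B)\setminus\Delta$ and the new Kummer disc. Over $D$,
take $(\beta h)^{-1}(D)$ and delete the part of $\Delta$ lying over
$\beta^{-1}(D)\setminus D_Z$. Both spaces are finite over their bases, because
$\Delta$ is open and closed in $h^{-1}(Z\setminus B_Z)$ and $D_Z$ is open and
closed in $\beta^{-1}(D)$. They glue over $D\setminus B$ once we identify the
part of $\Delta$ over $D_Z\setminus B_Z$ with the corresponding part of the new
disc. The result is $Y$ with one disc exchanged for another, so it is connected.
\end{proof}

\section{Perturbations of Frobenius}\label{Sfrob}

\subsection{A family of rational functions}
Let $q$ be a power of $p$. Let $e_0$, $e_1$, $t$ and $e_\infty=e_0+e_1-t$ be
positive integers prime to $p$, with $e_0,e_1<q<e_\infty$. For
$R\in K\setminus\{0,1\}$ and $s\in K^\times$, put
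\begin{equation}\label{Ef}
f(y)=y^q+s\,\psi(y),\qquad \psi(y)=\frac{y^{e_0}(y-1)^{e_1}}{(y-R)^t}.
\end{equation}
The form $d\psi/\psi$ has four simple poles, and hence two zeros.

\begin{lemma}\label{Lf}
\begin{enumerate}
\item[(i)] Suppose the zeros $w_1$, $w_2$ of $d\psi/\psi$ are distinct. Then $f$
is a cover of degree $e_0+e_1$. It fixes $0$, $1$, $\infty$, with ramification
indices $e_0$, $e_1$, $e_\infty$. It has index $t$ at the pole $R$, index $2$ at
$w_1$ and $w_2$, and no other ramification.
\item[(ii)] Suppose also that $|R|=|R-1|\geq1$ and $|s||R|^{e_\infty-q}<1$.
Define $\tau$ by $\tau^{q+t}=|s||R|^{e_0+e_1}$. Then $\tau<|R|$, and
$\Delta=\{|y-R|<\tau\}$ is a Kummer disc of degree $t$ over the complement of
$\{|z-R^q|\leq\tau^q\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from $df=s\,d\psi$, the identity $y^q-1=(y-1)^q$, and the
inequalities on the exponents. For (ii), put $\theta=y-R$. Then
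\begin{equation}\label{Etail}
f-R^q=\theta^q+\theta^{-t}\cdot sy^{e_0}(y-1)^{e_1},
\end{equation}
and the coefficient of $\theta^{-t}$ has absolute value $\tau^{q+t}$ throughout
$|\theta|<|R|$. So the second term dominates for $|\theta|<\tau$, and Lemma
\ref{Lkummer} applies to $1/(f-R^q)$.
\end{proof}

\subsection{Absorbers}
\begin{prop}\label{Pabsorber}
Let $q\geq p^2$ be a power of $p$, and put $t=q-p-1$. Let $z$ be a coordinate on
$X$, and suppose $\xi_+,\xi_-\in K$ satisfy $|\xi_\pm|=\Lambda>1$ and
$|\xi_++\xi_-|=1$. Then there is a connected cover $f$ of $X$ of degree $q+1+t$
whose ramification points are the centers of the following six disjoint Kummer
discs.
\begin{enumerate}
\item[(a)] Discs of degrees $q-1$, $q-p+1$, $q+1$ over $\{|z|<\Lambda^{-2q}\}$,
$\{|z-1|<\Lambda^{-2q}\}$, $\{|1/z|<\Lambda^{-2q}\}$, with centers over $0$, $1$,
$\infty$ respectively.
\item[(b)] Discs of degree $2$ over $\{|z-\xi_\pm|<\Lambda^{-1}\}$, with centers
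over $\xi_\pm$.
\item[(c)] A disc $\Delta$ of degree $t$ over $X\setminus B$, with center over
$\infty$. Here $B$ is a closed disc of radius less than $|z_0|$ about a point
$z_0$ with $|z_0|=\Lambda^2$.
\end{enumerate}
Moreover, for every open disc $D$ with $B\subset D\subseteq\{|z-z_0|<|z_0|\}$,
the following holds.
\begin{enumerate}
\item[(d)] There is a connected component of $f^{-1}(D)$, disjoint from the discs
in (a) and (b), that has exactly two components over $D\setminus B$. One lies in
$\Delta$, and the other has degree $q$.
\end{enumerate}
\end{prop}

We call $f$ an \emph{absorber}, and $B$ its \emph{hole}.

\begin{proof}
In (\ref{Ef}) take $e_0=q-1$, $e_1=q-p+1$ and $R=w^2$. Then $e_\infty=q+1$, and
$$\frac{\psi'}{\psi}=-\frac1y+\frac1{y-1}+\frac1{y-R}
=\frac{y^2-R}{y(y-1)(y-R)}$$
vanishes at $\pm w$. Since $t$ is odd,
$$f(w)=w^q-sw^p(w-1)^2,\qquad f(-w)=-w^q+sw^p(w+1)^2.$$
So the equations $f(\pm w)=\xi_\pm$ are equivalent to
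$$4sw^{p+1}=\xi_++\xi_-,\qquad
4w^{q+1}-(\xi_++\xi_-)(w^2+1)-2(\xi_+-\xi_-)w=0.$$
As $|\xi_+-\xi_-|=\Lambda$, the Newton polygon gives a solution with
$|w|=W:=\Lambda^{1/q}$. Then $|s|=W^{-p-1}$ and $|sR|<1$. Lemma \ref{Lf} gives
the list of ramification points, and gives (c) with $z_0=R^q$. If $D$ has radius
$\rho$, then (\ref{Etail}) shows that the annulus defined by
$|\theta|^t>\tau^{q+t}/\rho$ and $|\theta|^q<\rho$ is a component of
$f^{-1}(D)$. Over $D\setminus B$ it consists of the parts $|\theta|<\tau$ and
$|\theta|>\tau$, of degrees $t$ and $q$. This is the component in (d).

\emph{To (a):} Let $a\in\{0,1\}$ and $\theta=y-a$. For $|\theta|<1$ we have
$f-a=\theta^{e_a}(\theta^{q-e_a}+U)$, where $|U|$ is the constant
$c=|s|W^{-2t}=W^{p+1-2q}>\Lambda^{-2}$. By Lemma \ref{Lkummer} we get a Kummer
disc over a disc of radius $c^{q/(q-e_a)}>\Lambda^{-2q}$. For $|y|>|s|^{-1}$, the
function $f$ is $sy^{q+1}$ times a unit of absolute value $1$. This gives a
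Kummer disc over $\{|z|>\Lambda^{p+1}\}$. Now shrink these three discs.

\emph{To (b):} Write
$f(\pm w+\theta)-\xi_\pm=\theta^q+\sum_{i\geq2}b_i\theta^i$. We have
$|s\psi(\pm w)|=W$, and $\psi$ has no zero or pole at distance less than $W$ from
$\pm w$. Thus $|b_i|\leq W^{1-i}$. The derivative of $\psi'/\psi$ at $\pm w$ has
absolute value $W^{-3}$, so $|b_2|=W^{-2}$. Hence the quadratic term dominates on
$|\theta|<W^{-1}$. This is a Kummer disc over a disc of radius
$W^{-4}\geq\Lambda^{-1}$, which we shrink.

The six discs lie in the disjoint sets $|y|<1$, $|y-1|<1$, $|y|>|R|$,
$|y\mp w|<1$ and $|y-R|<|R|$. The last of these also contains the component in
(d).
\end{proof}

\begin{remark}\label{Rvancycles}
At the Gauss point, $f$ reduces to $y\mapsto y^q$. Over $B$ it has an \'etale
tail $\theta\mapsto\theta^q+\theta^{-t}$, which contains no branch point and has
conductor $\sigma=(q+t)/(q-1)$. For three-point covers with cyclic $p$-Sylow
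subgroup, the vanishing cycles formula of \cite{Ra:sp} and \cite{Ob:vc} reads
$\sum_{\rm new}(\sigma_b-1)+\sum_{\rm prim}\sigma_b=1$. Here
$\sigma-1=(q-p)/(q-1)$, which is nearly $1$. The formula explains the choice of
exponents, but it is not used in the proof.
\end{remark}

\section{Plugs}\label{Splugs}

For $0\leq i<\chi$, consider the triple $\{0,\lambda^i,\infty\}\subset S$. The
\emph{charts} of this triple are the coordinate $x/\lambda^i$ and its two images
under the cyclic permutations of $0$, $1$, $\infty$. There are $3\chi$ charts in
all. In this section we fix one chart $z$, and name points by their
$z$-coordinates.

The \emph{local coordinates} at $a=0,1,\infty$ are $z_a=z$, $z-1$, $1/z$. A point
$\xi$ is \emph{near $a$, of depth $\nu$}, if $\nu=v(z_a(\xi))$ is positive and
finite. In this case we put
$$B(\xi)=\{v(z_a-z_a(\xi))\geq4\nu\}.$$
These notions are preserved by the six M\"obius transformations that permute $0$,
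$1$, $\infty$. Since $\chi\geq2$, some point of $S$ has depth $1$.

\begin{definition}
A \emph{plug at $\xi$} is a connected cover of $X$, branched only over $S$,
together with a Kummer disc of degree $2$ over $X\setminus B(\xi)$ whose center
lies over $\{0,1,\infty\}\setminus\{a\}$. Its \emph{weight} is its degree minus
$2$.
\end{definition}

Suppose a cover has a Kummer disc of degree $2$, centered over $\xi$, over an
open disc that contains $B(\xi)$ and lies in the residue disc of $a$. Splicing it
to a plug at $\xi$ removes the ramification point, creates no branch point
outside $S$, and raises the degree by the weight of the plug.

\begin{prop}\label{Pcontract}
There are positive integers $Q$ and $C_0$, depending only on $p$, with the
following property. Let $a\neq b$ lie in $\{0,1,\infty\}$, and let $\xi$ be near
$a$, of depth $\nu$. Suppose that either there is a plug of weight $\omega$ at
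$\xi$, or $\xi\in S$ and $\omega=0$. Let $M\geq2$ be prime to $p$. Then there are
plugs of weight at most $2\omega+C_0M$ at two points $\xi_+$, $\xi_-$ near $b$,
of depth $\nu/(MQ)$. The two plugs have the same ramification indices over each
point of $S$, and their centers lie over the same point. If $b=\infty$, then
$|\xi_++\xi_-|=1$.
\end{prop}

\begin{proof}
The first three steps take place over $k$ and depend only on $p$.

\emph{Step 1: a two-parameter family.} In (\ref{Ef}) take $q=p^2$,
$e_0=e_1=q-1$ and $t=2$. Then $e_\infty=2q-4$, and
$$\frac{\psi'}{\psi}=-\frac{4y^2-(2R+3)y+R}{y(y-1)(y-R)}.$$
The numerator has discriminant $(2R-1)^2+8$, so its roots $w_1$, $w_2$ are
distinct separable algebraic functions of $R$. Their derivatives
$w_j'=(2w_j-1)/(8w_j-2R-3)$ are nonzero. Put $G_j=\psi(w_j)$. Since $w_j$ is a
critical point of $\psi$,
$$\frac{d}{dR}\log\frac{G_1}{G_2}=\frac2{w_1-R}-\frac2{w_2-R}\neq0.$$
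Hence $G_1/G_2$ is not a $p$th power, and so
\begin{equation}\label{Enondeg}
G_1/(w_1')^q\neq G_2/(w_2')^q.
\end{equation}
Choose $R_0\in k$ at which the values of $0,1,R,w_1,w_2$ are distinct, the $w_j'$
are nonzero, and (\ref{Enondeg}) holds. Put $R=R_0+\eta$ and $u=\eta^q$. Then
$G_j\in k[[\eta]]^\times$, and $w_j^q=\phi_j(u)$ for a series $\phi_j\in k[[u]]$
with $\phi_j'(0)=w_j'(R_0)^q\neq0$.

\emph{Step 2: an auxiliary polynomial.} We claim that there is a polynomial
$\gamma\in k[T]$ that defines a (tame) cover and satisfies
\begin{gather*}
\gamma(\phi_1(u))\equiv u,\qquad\gamma(\phi_2(u))\equiv u+u^5\pmod{u^6},\\
\gamma(R_0^q+u)\equiv1+u+\kappa u^2\pmod{u^3},
\end{gather*}
where $\kappa$ is a fixed element of $k\setminus\FF_p$. These are conditions on
jets at three distinct points, so some polynomial $\gamma_0$ satisfies them. Let
$\Pi$ be a $p$th power of degree greater than $\deg\gamma_0$ that vanishes only
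at these points, to order at least $6$. Put $\gamma=\gamma_0+(T^2+\alpha T)\Pi$.
Its degree is prime to $p$, and $\gamma'=\Pi\cdot(\gamma_0'/\Pi+2T+\alpha)$. The
function $\gamma_0'/\Pi+2T$ has nonzero derivative, and $\gamma_0'$ does not
vanish at the zeros of $\Pi$. So for general $\alpha\in k$ all zeros of $\gamma'$
are simple. This proves the claim.

Choose a finite field containing $\gamma(0)$, $\gamma(1)$ and the finite critical
values of $\gamma$, and let $Q$ be the order of its multiplicative group. Then
$Q$ is even. For $p\nmid M$, the map $\gamma^{MQ}$ is a cover branched only over
$\{0,1,\infty\}$, and it sends this set into itself.

\emph{Step 3: matching the two critical values.} Put $s=u^5\sigma$, with $\sigma$
an unknown. The critical values $f(w_j)=\phi_j(u)+u^5\sigma G_j$ satisfy
$$\frac{\gamma(f(w_1))-\gamma(f(w_2))}{u^5}\equiv
-1+\Bigl(\frac{G_1}{\phi_1'(0)}-\frac{G_2}{\phi_2'(0)}\Bigr)\sigma\pmod\eta,$$
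where the left side lies in $k[[\eta]][\sigma]$. By (\ref{Enondeg}) and Hensel's
lemma, it has a root $\sigma\in k[[\eta]]^\times$. With this choice,
$$H:=\gamma(f(w_1))=\gamma(f(w_2))\in u+u^5k[[\eta]].$$

\emph{Step 4: the plugs.} Let $\iota$ be the M\"obius transformation permuting
$0$, $1$, $\infty$ with $\iota(0)=a$ and $\iota(1)=b$. Put
$\beta=\iota\circ\gamma^{MQ}$ and $\nu'=\nu/(MQ)$. Choose $c\in K$ with
$c^{MQ}=\iota^{-1}(\xi)$. By Weierstrass preparation there are $\eta_\pm$ in the
maximal ideal of $K$ with $H(\eta_\pm)=\pm c$. Specialize $\eta$ to either of
them. Then
$$v(u)=\nu',\qquad v(s)=5\nu',\qquad\beta(f(w_1))=\beta(f(w_2))=\xi.$$

By Lemma \ref{Lf}, $f$ has a Kummer disc $\Delta$ of degree $2$ over the
complement of
$$B_Z=\{v(T-R^q)\geq5\nu'q/(q+2)\}.$$
As $q\geq9$, we have $5q/(q+2)>4$. The map $\beta$ is an isometry from the
residue disc of $R_0^q$ onto the residue disc of $b$. So
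$\xi_\pm:=\beta(R^q)=\beta(R_0^q+u)$ has depth $\nu'$, and
$\beta(B_Z)\subset B(\xi_\pm)$. Apply Lemma \ref{Lpush}, placing the new center
over $a$, and shrink the new disc. We get a connected cover of degree
$(2q-4)MQ\deg\gamma+2$ with a Kummer disc of degree $2$ over
$X\setminus B(\xi_\pm)$. Its only ramification points not lying over
$\{0,1,\infty\}$ are $w_1$ and $w_2$, which lie over $\xi$. If $\xi\in S$, this
cover is a plug.

Otherwise we must remove $w_1$ and $w_2$. We have
$f(w_j+\theta)-f(w_j)=\theta^q+s\sum_{i\geq2}b_i\theta^i$, with $|b_i|\leq1$ and
$|b_2|=1$. By Lemma \ref{Lkummer}, $w_j$ is the center of a Kummer disc of $f$
over a disc of radius $|s|^{q/(q-2)}>|s|^2$, disjoint from $\Delta$. Now $\gamma$
is an isometry on the residue disc of $f(w_j)$, and the $(MQ)$th power map is an
isomorphism on $\{|T\mp c|<|c|\}$ that preserves relative distances. After
shrinking, $w_j$ is therefore the center of a Kummer disc of $\beta\circ f$ over
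$$\{v(z_a-z_a(\xi))>\nu+10\nu'\}.$$
This contains $B(\xi)$, because $MQ\geq4$. Splice each of the two discs to a copy
of the given plug. The result is a plug at $\xi_\pm$ of weight $2\omega+C_0M$,
where $C_0=(2q-4)Q\deg\gamma$.

The points of $\beta^{-1}\{0,1,\infty\}$ are defined over $k$. Hence they lie
outside $B_Z$, and they differ from the $f(w_j)$. So the ramification indices of
the new plug over each point of $S$ do not depend on the sign.

Finally, suppose $b=\infty$. Then $\iota(T)$ is $1+1/(T-1)$ or $-1/(T-1)$, and
$$\frac1{\gamma(R_0^q+u)^{MQ}-1}
=\frac1{MQ}\Bigl(\frac1u-\kappa-\frac{MQ-1}2\Bigr)+O(u).$$
The two values of $u$ are $\pm c+O(c^5)$, so the sum of their reciprocals is
$O(c^3)$. Thus $\xi_++\xi_-$ is integral, with residue in
$\pm2\kappa/(MQ)+\FF_p$. This residue is nonzero since $\kappa\notin\FF_p$.
\end{proof}

\begin{corollary}\label{Cplugs}
For every large integer $L$, there are at least $2^{L^2/2}$ distinct numbers
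$0<\nu\leq2^{-L(L-1)}$ with the following property. There are points $\xi_\pm$
near $\infty$, of depth $\nu$ and with $|\xi_++\xi_-|=1$, carrying plugs of
weight at most $C_04^L$. Apart from their centers, the two plugs have the same
ramification indices over each point of $S$.
\end{corollary}

\begin{proof}
Choose distinct primes $M_1,\ldots,M_L$ in $(2^{L-1},2^L]$. Start from a point of
$S$ of depth $1$, and apply Proposition \ref{Pcontract} with $M_1,\ldots,M_L$ in
turn, arranging that $b=\infty$ at the last step. The final weight is at most
$C_02^L(2^L-1)$, and the final depth is $1/(Q^LM_1\cdots M_L)$. Different sets of
primes give different depths. The interval contains at least $c\,2^L/L$ primes
for some $c>0$, so there are at least $(c\,2^L/L^2)^L\geq2^{L^2/2}$ sets.
\end{proof}

\section{Counting covers with extra branch points}\label{Score}

Let $q\geq p^2$ be a power of $p$, let $t=q-p-1$, and let $N$ be even. Suppose
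that in each of the $3\chi$ charts $z$ we are given points $z_1,\ldots,z_N$ near
$\infty$, with strictly increasing depths less than $1/3$. Put
$D_l=\{|z-z_l|<|z_l|\}$, and let $B_l\subset D_l$ be a closed disc containing
$z_l$. Let $U_0$ be the union, over all charts, of the sets
$\{0<v(1/z)<1/3\}\setminus\bigcup_lB_l$.

\begin{prop}\label{Pcore}
Let $n\geq5q^3$ be prime. There are at least
$$\bigl(n/5q^3\bigr)^{3\chi N(t-1/2)}$$
connected covers $V\to X$ of degree $n$, pairwise non-isomorphic over $U_0$, with
the following ramification. Each $V$ is totally ramified over every point of $S$.
Its other ramification points are the centers of Kummer discs of degree $t$, one
over each $D_l$ in each chart, centered over $z_l$.
\end{prop}

We call these covers \emph{cores}.

\begin{proof}
Choose $0<\mu<q$ with $t\mu\equiv n\pmod q$; then $p\nmid\mu$. Choose integers
$\mu_1<\cdots<\mu_{t-1}$ in $(n/4q,n/2q]$, all congruent to $\mu$ modulo $q$, and
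put $\mu_t=n-\sum_{j<t}\mu_j$. Then $\mu_t>n/2$ and $\mu_t\equiv\mu\pmod q$. The
number of choices is at least
$$\binom{\lfloor n/4q^2\rfloor}{t-1}\geq(n/5q^3)^{t-1}.$$
For a primitive $t$th root of unity $\zeta\in k$, put
$$h(y)=\prod_{j=1}^t(1-\zeta^jy)^{\mu_j}=(1-y^t)^\mu P(y)^q,\qquad P(0)=1.$$
Then $h'=-\mu ty^{t-1}(1-y^t)^{\mu-1}P^q$. Since $t<q$, we also have
$h=1-\mu y^t+O(y^{t+1})$. So $h$ is a cover of degree $n$, with indices
$\mu_1,\ldots,\mu_t$ over $0$, index $n$ over $\infty$, and one further
ramification point, of index $t$, over $1$. As $h$ is defined over $k$, the
residue discs of these points are Kummer discs over the residue discs of $0$,
$\infty$ and $1$.

For each triple $\{0,\lambda^i,\infty\}$, begin with the cover
$y^n=x(x-\lambda^i)$. Since $n$ is odd, it has a Kummer disc of degree $n$ over
$\{|z|>1\}$ in each of the three charts $z$ of the triple. In each chart, choose
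$(\mu_j)$ and take the two covers
$$z_1/z=h(y),\qquad z/z_2=h(y).$$
Splice the disc of degree $n$ over $\{|z|>1\}$ to the disc of degree $n$ of the
first cover, which lies over $\{|z|<|z_1|\}$. For each $j$, splice the disc of
degree $\mu_j$ of the first cover to that of the second. The annulus involved is
$\{|z_1|<|z|<|z_2|\}$, and there are $\prod\mu_j\geq(n/4q)^t$ ways to do this. We
are left with a disc of degree $n$ over $\{|z|>|z_2|\}$. Repeat with $z_3,z_4$
and a new choice of $(\mu_j)$, and so on.

Lastly, for $0\leq i<\chi-1$, the $i$th and $(i+1)$st triples have remaining
discs of degree $n$ that can be shrunk to lie over
\begin{equation}\label{Eneck}
\{v(x)>i+1/3\}\quad\text{and}\quad\{v(x)<i+2/3\}
\end{equation}
respectively. Splice these. The resulting cover $V$ is connected, has degree $n$,
and has the stated ramification. For each of the $3\chi N/2$ pairs of points we
made at least $(n/5q^3)^{2t-1}$ choices.

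Suppose two of these covers are isomorphic over $U_0$. Comparing degrees of
components over the annuli shows that they use the same $(\mu_j)$ for each pair.
Over the part of $U_0$ between the circles adjacent to $|z|=|z_l|$, the
isomorphism is then an automorphism of the cover defined by $h$. The Gauss point
of the circle $|z|=|z_l|$ has one preimage, with separable residue extension
$k(y)/k(h)$ of degree $n$. The induced automorphism of $k(y)$ fixes the $t\geq3$
zeros of $h$, because their multiplicities are distinct. So it is trivial, and
hence so is the automorphism of the cover. It follows that the splicings of the
discs of degree $\mu_j$ were the same.
\end{proof}

\section{The main theorem}\label{Sproof}

\subsection{Assembling the covers}\label{Sassemble}
Let $d$ be large. Put $L=\lceil\sqrt{2\log_2d}\,\rceil$. Choose a power $q$ of
$p$ and a prime $n$ with
$$8^L\leq q<p\,8^L,\qquad 2^{-L}d\leq n\leq2^{1-L}d,$$
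and put $t=q-p-1$. Note that $q=d^{o(1)}$. Let $N\leq d$ be an even integer, to
be fixed below. Choose $g$ disjoint pairs of points of $S$, one of which is
$\{0,\infty\}$ if $g>0$.

In each chart, take $N$ of the depths $\nu$ in Corollary \ref{Cplugs}. For each
of them take the two plugs at $\xi_\pm$, and the absorber that Proposition
\ref{Pabsorber} attaches to $\xi_\pm$. For large $d$ we have $2q\nu<1/3$. The
holes of these absorbers lie at the distinct depths $2\nu$, so they can serve as
the discs $B_l$ of \S\ref{Score}. Choose a core $V$, and make the following
splicings.

\begin{enumerate}
\item[(1)] Splice the disc (c) of each absorber to the corresponding disc of
degree $t$ of $V$.
\item[(2)] Splice the two discs (b) of each absorber to its two plugs. This is
allowed, since $B(\xi_\pm)=\{|z-\xi_\pm|\leq\Lambda^{-2}\}$.
\item[(3)] Let $0\leq i<\chi-1$. After shrinking, the discs (a) of the absorbers
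of the $i$th triple include $N$ discs of each of the degrees $q-1$, $q-p+1$,
$q+1$ over the first set in (\ref{Eneck}). The same is true for the $(i+1)$st
triple and the second set. Splice these discs in pairs.
\end{enumerate}

Already after (1) and (2), the cover is connected and branched only over $S$.
The purpose of (3) is to lower the degree. After (3), over every point of $S$
there is one ramification point of index $n$, and there are $N$ of each of the
indices $q-1$, $q-p+1$, $q+1$. All other ramification comes from plugs. Those
indices are less than $n$, and by Corollary \ref{Cplugs} each occurs an even
number of times over each point of $S$.

Next we make the ramification over the two points of each chosen pair
$\{a,a'\}$ equal. For every two excess points of index $m>1$ over $a'$, add two
cyclic covers of degree $m$ as new components. The first is branched over
$\{a,b\}$ and the second over $\{a,b'\}$, where either $\{b,b'\}$ is another
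chosen pair, or $b=b'$ is an unpaired point of $S$. One of these options exists
because $2g+r\geq4$. This does not disturb the balance at any other pair.

The plugs and the new components add $O(4^LN)$ to the degree. So the total degree
is
$$d_0=n+3\chi N(q+1)-(\chi-1)N(3q-p+1)+O(4^LN).$$
Hence $3Nq\leq d_0\leq n+3Nq(1+C_12^{-L})$ for a constant $C_1$. We let $N$ be
the largest even integer for which this upper bound is at most $d-2q^2$. Then
\begin{equation}\label{EN}
3Nq=d\,(1-O(2^{-L})),\qquad 2q^2\leq d-d_0=O(2^{-L}d).
\end{equation}
Since $q-p+1$ is odd and $(q\pm1)/2$ are consecutive integers, we can write
$$d-d_0=j_1(q-1)+j_2(q-p+1)+j_3(q+1)$$
with integers $j_i\geq0$. By (\ref{EN}), each $j_i\leq N$. For $i=0$, omit $j_1$,
$j_2$, $j_3$ of the splicings (3) of the respective degrees. The degree becomes
exactly $d$. Each omission leaves two ramification points of the same index, one
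over $x=0$ and one over $x=\infty$, so the pairs stay balanced.

For $a\in S$, let $x_a=x-a$, or $1/x$ if $a=\infty$. Choose $\epsilon\in
K^\times$ so small that the discs $|x_a|\leq|\epsilon|^{1/3}$ are disjoint from
one another, from $U_0$ and from the holes. We also require that, for each of the
finitely many cores, our cover is a disjoint union of Kummer discs over each
$\{|x_a|<|\epsilon|^{1/3}\}$. For every chosen pair, delete the discs
$|x_a|\leq|\epsilon|^{2/3}$ and $|x_{a'}|\leq|\epsilon|^{2/3}$, and identify the
two adjoining annuli by $x_ax_{a'}=\epsilon$. This gives a Mumford curve $X'$ of
genus $g$ (\cite[Chapter 5]{FvdP}), marked at the $r$ unpaired points of $S$. If
$g=0$, then $X'=X$.

Our cover restricts to isomorphic covers of the two annuli of each pair, so it
glues to a cover $Y\to X'$. We match each added point over $a$ with one of the
excess points over $a'$ for which it was added. Then $Y$ is connected. It has
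degree $d$, and is branched only over the marked points.

Let $U\subset X'$ be the complement of the holes. Fix a point $a\in S$, and let
$A\subset U$ be the annulus $|\epsilon|^{2/3}<|x_a|<|\epsilon|^{1/3}$. Over $A$,
the cover $Y$ is a disjoint union of cyclic covers. One has degree $n$, and the
others have smaller degree. The splicings (1) do not change $V$ outside the
holes, and the annuli of degree $n$ are glued to each other. So the component
$V'$ of $Y|_U$ containing the annulus of degree $n$ has degree $n$, and it equals
$V$ over $U_0$. In particular, \emph{different cores give non-isomorphic covers
$Y\to X'$.}

\subsection{The monodromy group}
\begin{lemma}\label{Lalt}
The monodromy group of $Y\to X'$ is $A_d$ or $S_d$.
\end{lemma}

\begin{proof}
The monodromy over $A$ is generated by a permutation with one $n$-cycle and
otherwise shorter cycles. Since $n$ is prime, some power of it is an $n$-cycle.
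By Jordan's theorem (\cite[Theorem 3.3E]{DiMo}), a primitive subgroup of $S_d$
containing a cycle of prime length at most $d-3$ contains $A_d$. So it suffices
to prove primitivity.

Suppose $Y\to Y_0\to X'$ is a factorization with $Y\neq Y_0$. A cycle of prime
length cannot move a block of size greater than $1$, so the $n$-cycle is
supported in one block. Hence the image of $V'$ in $Y_0$ has degree $1$ over $U$.
We claim that this section extends over each hole $B$.

Let $E\subset Y$ be the component over $D\supset B$ given by Proposition
\ref{Pabsorber} (d), and let $E_0$ be its image in $Y_0$. Over $D\setminus B$,
the space $E$ has two components, of degrees $t$ and $q$. The first lies in $V'$,
so its image has degree $1$. If the second had a different image, then the degree
of $E\to E_0$ would be equal to $t$ and would divide $q$. This is impossible, as
$t>1$ is prime to $p$. So $E_0$ has degree $1$ over $D$, which proves the claim.

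Thus the connected cover $Y_0\to X'$ has a section, and $Y_0=X'$.
\end{proof}

\subsection{Proof of Theorem \ref{Tmain}}
By Proposition \ref{Pcore}, \S\ref{Sassemble} and Lemma \ref{Lalt}, the curve
$X'$ has at least $(n/5q^3)^{3\chi N(t-1/2)}$ non-isomorphic covers of the
required kind. We have $\log(n/5q^3)=\log d-O(L)$. By (\ref{EN}), the exponent is
$\chi d\,(1-O(2^{-L}))$. Since $2^{-L}\log d\to0$, the logarithm of the number of
covers is at least
$$\chi d\log d-O(dL)=\chi\log d!-O\bigl(d\sqrt{\log d}\,\bigr).$$
By \S\ref{Sspec}, the same lower bound holds for the generic curve, and
$a_d=O(d\,(d!)^\chi)$. This proves the theorem. For $g=0$ the curve $X'$ is $X$
for every $d$, which gives Remark \ref{Rmain} (iii). \qed

\subsection{Good reduction and Galois groups}
We keep the hypotheses of Theorem \ref{Tmain}.

\begin{corollary}
Consider a smooth curve of type $(g,r)$ over a complete discrete valuation ring
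of mixed characteristic $(0,p)$ with algebraically closed residue field, whose
special fiber is generic. Let $T_d$ be the number of connected covers of degree
$d$ of the geometric generic fiber that are branched only at the marked points.
Then $T_d^{\,1-o(1)}$ of them have monodromy group $A_d$ or $S_d$ and have
potentially good reduction to a tame cover.
\end{corollary}

\begin{proof}
Tame covers of the special fiber lift uniquely, with the same monodromy group
(\cite[XIII]{SGA1}), and $T_d=O(d\,(d!)^\chi)$.
\end{proof}

\begin{corollary}
For large $d$, the group $\pi_1^t$ of the generic curve has a finite quotient
containing $A_d^{\,m}$ with index at most $2$, where $m=(d!)^{\chi-o(1)}$.
\end{corollary}

\begin{proof}
For $d\geq7$, the covers in Theorem \ref{Tmain} have distinct Galois closures. A
proportion at least $2^{-\chi-2}$ of them have the same sign character. On the
kernel of this character they define surjections to the simple group $A_d$ with
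distinct kernels, so the product of these surjections is surjective.
\end{proof}

\begin{question}
Does Theorem \ref{Tmain} hold for curves over $\ol{\FF}_p$, and in particular for
three-point covers?
\end{question}

\end{document}
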